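\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{microtype,float,enumitem}
\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathrm e}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\one}{\mathbf 1}
\newcommand{\VV}{\mathcal V}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{I.I.D. Prophet Secretary for Matroids\\[3pt]
 \large The Hill--Kertz Constant $0.7454$ on Every Matroid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
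In the i.i.d.\ matroid prophet-secretary problem, each element of a known
matroid arrives once, in uniformly random order, with a weight drawn
independently from a known common law. An online algorithm selects an
independent set and is compared with the expected offline optimum. In rank
one the optimal ratio is the Hill--Kertz constant $0.74544\ldots$. Esfandiari
and Hajiaghayi recently obtained $0.6767$ for general matroids and asked
whether the rank-one constant can be reached.

We show that it can. Every matroid and every common law admit an online
algorithm with the Hill--Kertz ratio, and this is optimal. For every
$\varepsilon>0$, a ratio within $\varepsilon$ of this constant is attained in
time polynomial in the number of elements and $1/\varepsilon$, using an
independence oracle and the quantiles of the observed weights.

The proof bounds the remaining reward by the expected rank of a random sample
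in which the contribution of each element is capped. Its main tool is a
Poincar\'e-type inequality for the event that a sample spans an element. This
inequality charges the cost of each acceptance to pairs of elements, and the
exchange axiom makes the charges balance.
\end{abstract}

\section{Introduction}

A recurring question in online selection is whether a matroid constraint is
any harder than the choice of a single element. For independent weights in a
fixed order it is not: Kleinberg and Weinberg~\cite{KW12} extended the optimal
factor $1/2$ to all matroids. The same has now been shown for the secretary
problem and for the single-sample prophet inequality~\cite{ABHHMS26}.

For identically distributed weights the question has remained open. Hill and
Kertz~\cite{HK82}, Kertz~\cite{Ker86}, and Correa et al.~\cite{CFHOV21}
determined the optimal single-choice ratio. It is the number
$c=0.74544\ldots$ defined by
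\begin{equation}\label{eq:hk}
 \int_0^1\frac{dy}{c^{-1}-1+y-y\log y}=1 .
\end{equation}
For matroids in random order, Ehsani et al.~\cite{EHKS18} proved the ratio
$1-1/\ee$. Esfandiari and Hajiaghayi~\cite{EH26} raised it to $0.6767$ for
i.i.d.\ weights. They also proved that this is the limit of any argument that
pays, at each arrival, for a fixed fraction of the drop in the prophet's
value. They left open whether $c$ is attainable on every matroid in random
order~\cite[Section~3.1]{EH26}. We answer this question.

\subsection{Model and results}

The algorithm knows a matroid $M$ on $n$ elements and a law $F$ on
$[0,\infty)$ of finite mean. The weights are independent draws from $F$. The
elements arrive in a uniformly random order, independent of the weights. Each
is accepted or rejected when its label and weight are revealed, and the
accepted set must be independent. Let $V_M(F)$ be the expected weight of an
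optimal online policy, and let $P_M(F)$ be the expected weight of a
maximum-weight basis.

\begin{theorem}[The optimal ratio]\label{thm:main}
For every finite matroid $M$ and every nonnegative law $F$ of finite mean,
\[
 V_M(F)\ge c\,P_M(F),\qquad c=0.74544\ldots .
\]
\end{theorem}

No larger constant is possible, even in rank one~\cite{HK82,Ker86}. The common
law is also necessary, since for different laws no single-choice algorithm in
random order exceeds $0.7235$~\cite{GMS23}. The proof supplies explicit
acceptance cutoffs, and these can be approximated efficiently.

\begin{theorem}[Polynomial time]\label{thm:poly}
For every $\varepsilon>0$ there is a randomized $(c-\varepsilon)$-competitive
algorithm that uses $\operatorname{poly}(n,1/\varepsilon)$ independence
queries, arithmetic operations, and uniform draws. It uses the law and the
weights only through the quantile of each arriving weight.
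\end{theorem}

Two consequences follow from known reductions.

\begin{corollary}[Cutoffs and prices]\label{cor:prices}
Let $M$ be a finite matroid.
\begin{enumerate}[label=(\alph*),itemsep=1pt,topsep=3pt]
\item One table of quantile cutoffs, depending only on $M$, is $c$-competitive
for every common law.
\item Suppose the elements are buyers with bounded i.i.d.\ private values who
arrive in random order, and the served buyers must form an independent set.
Then adaptive, randomized posted prices earn at least a fraction $c$ of the
revenue of the optimal auction.
\end{enumerate}
\end{corollary}

\subsection{Approach and techniques}

\paragraph{A promise for every band.}
As in~\cite{EH26}, we count the accepted elements whose weights lie in the top
$v$ fraction of the law, for all $v$ at once. Consider first a large parallel
class of $k$ elements. Suppose the Hill--Kertz policy has accepted nothing by
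time $t$. Its expected future count in this band is $A\,z(kv)$, where $z(0)=0$,
$z'=\min\{\kappa,1-z\}$, and $A,\kappa$ depend only on $t$. We read $z$ as the
expected rank of a sample that grows with $v$. The sample is thinned whenever
an element would add rank at a rate above $\kappa$. This description makes
sense in any matroid, and it defines our potential. Contraction only lowers
the contribution of each element, so the old sample still obeys the caps after
an acceptance.

\paragraph{Charging pairs.}
The cost of accepting $j$ in a band is at most $A$ times the probability that
the sample spans $j$. Lemma~\ref{lem:span} bounds this probability by a sum
over the elements $i$ that are parallel to $j$ after a larger sample is
contracted. The weight of $i$ is at most the rank it has contributed, which is
the quantity we have capped. Being parallel is a symmetric relation. After
summing over the arriving label, we can therefore exchange $i$ and $j$, and
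the total charge telescopes. An individual element need not pay for itself.
This is where we use the random order.

\paragraph{Elements that arrive only once.}
Given that an element has not been accepted, its arrival rate increases, and
it increases at different speeds for different elements. The potential must
use this growth: without it, even a one-element matroid would give only
$1-1/\ee$. Unequal rates, however, disturb the symmetry of the charges. We
represent an element of rate $\mu$ by $\mu/x$ parallel copies of size $x$.
Lemma~\ref{lem:two} shows that the charging loses nothing as long as all sizes
lie in $[1,2]$. We tie the size to the amount by which the element has been
thinned. The size can then grow as fast as the analysis requires and still
never exceed $2$.

\subsection{Related work}

\paragraph{Identical distributions.}
Abolhassani et al.~\cite{AEEHKL17} obtained $0.738$ for a single choice before
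Correa et al.~\cite{CFHOV21} attained $c$ with quantile thresholds.
Allaart~\cite{All07} studied Poisson arrivals. The clock in
Section~\ref{sec:prelim} is a reparametrization of the differential equation
behind~\eqref{eq:hk}. Brustle, Perez-Salazar, and Verdugo~\cite{BPV} treated
cardinality constraints. Peng and Tang~\cite{PT26} compare the same constant
with single-choice order selection for different laws.

\paragraph{Matroids in random order.}
The prophet-secretary model is due to Esfandiari et al.~\cite{EHLM15}. Against
the ex-ante relaxation the tight matroid ratio is $1-1/\ee$~\cite{LS18}. The
closest work to ours is~\cite{EH26}. We take from it the accounting by bands
and the device of conditioning only on past acceptances. Its $0.6767$
guarantee holds in every fixed order, and it also exceeds $1-1/\ee$ for
different laws in random order. We do not determine the optimal ratio in either
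of those two models.

\paragraph{Tools.}
Pricing an element by the effect of its contraction on a sample goes back
to~\cite{KW12}. The expected rank of a Poisson sample was used by Dughmi,
Roughgarden, and Yan~\cite{DRY11}. The interpolation in Lemma~\ref{lem:span}
is a finite form of the covariance identity for Poisson processes on ordered
spaces~\cite{LP11}; what we add is the bound on its terms by contributions to
rank. Lemma~\ref{lem:compare} is Kamke's comparison principle~\cite{Kam32}. We
prove the forms we need.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:ineq} proves two
inequalities. Section~\ref{sec:sample} constructs the potential.
Section~\ref{sec:policy} defines the cutoffs and proves Theorem~\ref{thm:main}
and Corollary~\ref{cor:prices}. Appendix~\ref{app:poly} proves
Theorem~\ref{thm:poly}, and Appendix~\ref{app:clock} contains the one
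numerical estimate.

\section{Matroid preliminaries}\label{sec:prelim}

We write $r_N$ and $\cl_N$ for rank and closure in a matroid $N$, and $N|_R$
for its restriction to $R$. Loops affect neither the online nor the offline
value. We delete them throughout, including those created by a contraction
$N/e$.

\paragraph{Bands.}
Breaking ties at random gives each element an upper quantile $U_e$. The
quantiles are independent and uniform on $[0,1]$, and the weight is a
nonincreasing function of the quantile. The \emph{band} $v$ is
$\{e:U_e\le v\}$, and $R_M(v)$ denotes its expected rank. Greedy selects a
basis of every band, so
\begin{equation}\label{eq:bands}
 P_M(F)=\int_0^\infty R_M(1-F(z))\,dz .
\end{equation}
The expected weight of a policy is the same integral of its expected band
counts. Thinning a basis of a band shows that
$R_M(\lambda v)\ge\lambda R_M(v)$ for $0\le\lambda\le1$.

\paragraph{Poisson samples.}
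For $y\in\mathbb R_{\ge0}^{E(N)}$, let $\Pi(y)$ contain each $e$ independently
with probability $1-\ee^{-y_e}$. Every set function $\phi$ satisfies
$\partial_i\E\phi(\Pi)=\E[\phi(\Pi+i)-\phi(\Pi)]$. Define
\begin{align*}
 f_N(y)&=\E\,r_N(\Pi(y)),\\
 g_j(y)&=\partial_jf_N(y)=\Pr\bigl(j\notin\cl(\Pi(y))\bigr),\\
 K_{ij}(y)&=-\partial_ig_j(y)
   =\Pr\bigl(j\notin\cl(\Pi(y)),\ j\in\cl(\Pi(y)+i)\bigr).
\end{align*}
Then $K_{ij}=K_{ji}\ge0$ and $K_{jj}=g_j$. Moreover, $g_j(y)$ equals
$\ee^{-y_j}$ times a positive nonincreasing function of the other coordinates.

\paragraph{The clock.}
For $q\ge0$ put
\[
 \psi=(1+q)\ee^{-q},\qquad A=\frac{c\psi}{1-c+c\psi},\qquad
 \kappa=\frac1{1+q},\qquad \varrho=\frac1q\int_0^qA(q')\,dq' .
\]
Note that $q\kappa=1-\kappa$. The function $A$ decreases from $c$ to $0$, so
$A\le\varrho\le c$. Define time by $t(0)=0$ and $dt=A\kappa\,dq$. Substituting
$y=\ee^{-q}$ in~\eqref{eq:hk} gives $t(\infty)=1$. We regard
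$q,A,\kappa,\varrho$ as functions of $t\in(0,1)$. Differentiation gives
\begin{equation}\label{eq:clock}
 \dot A=-q(1-A),\qquad \dot\kappa=-\frac\kappa A,\qquad
 \dot\varrho=-\frac{\varrho-A}{(1-\kappa)A}.
\end{equation}
Appendix~\ref{app:clock} verifies that
\begin{equation}\label{eq:half}
 \varrho\,(1-\kappa)\le\tfrac12 .
\end{equation}

\section{Two structural inequalities}\label{sec:ineq}

The first inequality bounds the probability that a small sample spans $j$ in
terms of the elements that are pivotal for $j$ in a larger sample. Let
$g_{ij}(y)$ be the probability that $\Pi(y)$ spans neither $i$ nor $j$.

\begin{lemma}[Spanning and pivotal elements]\label{lem:span}
Let $y(\tau)$ be a nondecreasing, continuously differentiable path with
$y(0)=0$. For every element $j$ and all $0\le v\le s$,
\[
 g_j(y(s))\bigl(1-g_j(y(v))\bigr)
 \le\sum_iK_{ij}(y(s))\int_0^v g_{ij}(y(\tau))\,y_i'(\tau)\,d\tau .
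\]
\end{lemma}

\begin{proof}
For $\tau\le v$, take independent samples $S,S',T$ with intensities $y(\tau)$,
$y(\tau)$, and $y(s)-y(\tau)$. Let $I$ indicate that $S\cup T$ does not span
$j$. Let $P_i$ indicate that $S\cup T$ does not span $j$ but $(S\cup T)+i$
does. Define $I',P_i'$ in the same way from $S'\cup T$, and put
$\phi(\tau)=\E[II']$.

The set $S\cup T$ has the law of $\Pi(y(s))$ and is independent of $S'$. Hence
$\phi(0)=g_j(y(s))$ and $\phi(v)\le g_j(y(s))\,g_j(y(v))$. Differentiating in
the three intensities gives
\[
 \phi'(\tau)=\sum_iy_i'\,
 \E\Bigl[-P_iI'-IP_i'-\bigl((I-P_i)(I'-P_i')-II'\bigr)\Bigr]
 =-\sum_iy_i'\,\E[P_iP_i'] .
\]
If $P_i'=1$, then $S'$ spans neither $i$ nor $j$. This last event is
independent of $P_i$, so $\E[P_iP_i']\le K_{ij}(y(s))\,g_{ij}(y(\tau))$. Now
integrate over $[0,v]$.
\end{proof}

The second inequality concerns one real function. Its factor $1/2$ is what
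allows copies of different sizes.

\begin{lemma}[A factor of two]\label{lem:two}
Let $\chi:[0,v]\to[0,1)$ have $\chi(0)=0$ and a positive, continuous,
nondecreasing derivative. For every measurable $k:[0,v]\to[0,1]$,
\[
 \int_0^v\frac{k\,d\tau}{1-\chi}\le
 v\exp\left(\frac12\int_0^v\frac{k\chi'\,d\tau}{1-\chi}\right).
\]
\end{lemma}

\begin{proof}
Let $Y$ be the integral on the right; we may assume $Y>0$. Choose
$\tau_0\le v$ with $\chi(\tau_0)=1-\ee^{-Y}$, and let $k_0$ be the indicator
of $[0,\tau_0]$. Then $\int(k-k_0)\chi'/(1-\chi)=0$. Also
$(k-k_0)(1-\chi'/\chi'(\tau_0))\le0$ everywhere. Thus replacing $k$ by $k_0$
does not decrease the left side. By convexity,
$\chi(\tau)\le\chi(\tau_0)\tau/\tau_0$ on $[0,\tau_0]$, and so
\[
 \int_0^{\tau_0}\frac{d\tau}{1-\chi}\le\frac{\tau_0Y}{1-\ee^{-Y}}
 \le v\,\ee^{Y/2}.
\]
The last step is $Y\le2\sinh(Y/2)$.
\end{proof}

\section{A capped reference sample}\label{sec:sample}

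Fix $\sigma\in(0,1)$. We will only accept quantiles at most $\sigma$, and we
consider bands $0<v\le\sigma$.

Give the elements independent uniform arrival times in $[0,1]$. Suppose a
policy accepts $e$ at time $t$ when $U_e\le b_e(t)$, and remembers only its
acceptances. Given that $e$ has not been accepted, it arrives at rate
$\mu_e=1/(1-\int_0^tb_e)$. Accordingly, a \emph{state} is a triple $(N,t,\mu)$
in which $N$ is a loopless matroid, $0<t<1$, and $1\le\mu_e\le1/(1-t)$ for all
$e\in E(N)$. In this section the state is fixed. A prime denotes
differentiation in the quantile variable $s\in[0,\sigma]$.

\subsection{The potential}

The intensity of each element in the sample obeys two speed limits. One caps
its contribution to rank. The other is given by the following curves.

\paragraph{Tail curves.}
Fix an element and omit its subscript. For $0\le d\le s\le\sigma$ define
\begin{equation}\label{eq:curves}
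 x(d)=\min\Bigl\{\mu,\frac1{1-\varrho d}\Bigr\},\qquad
 C_d(s)=\int_d^s\frac{\mu\,d\tau}{1-x(d)(\tau-d)}
 =-\frac{\mu}{x(d)}\log\bigl(1-x(d)(s-d)\bigr).
\end{equation}
Thus $C_d(s)$ is the intensity of $\mu/x(d)$ copies, each present with
probability $x(d)(s-d)$. The number of copies need not be an integer. Since
$\varrho s<1$, the product $x(d)(s-d)$ is decreasing in $d$, and hence is at
most $s$. It follows that $C_d(s)$ decreases in $d$ at rate at least $\mu$,
from $C_0(s)=-\mu\log(1-s)$ to $0$.

For $0\le y\le C_0(s)$, let $d(s,y)$ be the unique $d$ with $C_d(s)=y$. Let
$h(s,y)$ be the slope of this curve:
\begin{equation}\label{eq:h}
 h(s,y)=\frac{\mu}{1-x(d)(s-d)}=\mu\exp\bigl(x(d)\,y/\mu\bigr),
 \qquad d=d(s,y).
\end{equation}
For $y>C_0(s)$, put $d(s,y)=0$ and $h(s,y)=\mu/(1-s)$. The function $d(s,y)$
is nonincreasing in $y$ and nondecreasing in $s$. The first formula
in~\eqref{eq:h} therefore shows that $h$ is nondecreasing in $y$, and the
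second that it is nondecreasing in $s$. Also $\mu\le h\le\mu/(1-s)$. By the
lower bound on the rate of decrease of $C_d$, both $d$ and $h$ are Lipschitz
in $(s,y,\mu,\varrho)$, with constants polynomial in $\mu$ and $1/(1-\sigma)$.

\paragraph{The sample.}
Let $\nu:[0,\sigma]\to\mathbb R_{\ge0}^{E(N)}$ solve
\begin{equation}\label{eq:ode}
 \nu(0)=0,\qquad
 \nu_e'=\Gamma_e(s,\nu):=
 \min\Bigl\{\frac{\kappa\mu_e}{g_e(\nu)},\ h_e(s,\nu_e)\Bigr\}.
\end{equation}
The field $\Gamma_e=\kappa\mu_e/\max\{g_e,\kappa\mu_e/h_e\}$ is bounded and
Lipschitz. It is nondecreasing in $s$ and in every coordinate of $\nu$. The
solution is therefore unique, and it depends continuously on $(t,\mu)$. The
potential for the band $v$ is
\[
 G_v(N,t,\mu)=A\,f_N(\nu(v)).
\]

\begin{lemma}[Comparison]\label{lem:compare}
Let $0<\lambda\le1$, and let $y,\tilde y$ be nonnegative Lipschitz paths on
$[0,v]$ that start at $0$. Suppose that, for all $e$ and some function
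$\operatorname{err}\ge0$,
\[
 y_e'\le\lambda\Gamma_e(s,y)+\operatorname{err}(s),\qquad
 \tilde y_e'\ge\lambda\Gamma_e(s,\tilde y).
\]
Then $y_e\le\tilde y_e+\ee^{\Lambda}\int_0^v\operatorname{err}$, where
$\Lambda$ is a Lipschitz constant of $\Gamma(s,\cdot)$ in the maximum norm.
\end{lemma}

\begin{proof}
Put $\Delta=\max_e(y_e-\tilde y_e)^+$. Monotonicity gives
$\Gamma_e(s,y)\le\Gamma_e(s,\tilde y+\Delta\one)
\le\Gamma_e(s,\tilde y)+\Lambda\Delta$. Hence
$\Delta(s)\le\int_0^s(\Lambda\Delta+\operatorname{err})$, and Gronwall's
inequality applies.
\end{proof}

\begin{lemma}[Initial value and contraction]\label{lem:basic}
We have $G_v(N,t,\one)\ge A\kappa\,R_N(v)$. At every state and for every $j$,
\[
 G_v(N/j,t,\mu)\ge G_v(N,t,\mu)-A\bigl(1-g_j(\nu(v))\bigr).
\]
\end{lemma}

\begin{proof}
When $\mu=\one$, the path $y_e(s)=-\log(1-\kappa s)$ has
$y_e'=\kappa\ee^{y_e}$. Since $g_e(y)\le\ee^{-y_e}$ and
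$h_e(s,y_e)=\ee^{y_e}$, it obeys both speed limits. Lemma~\ref{lem:compare}
gives $f_N(\nu(v))\ge R_N(\kappa v)\ge\kappa R_N(v)$.

Contracting $j$ can only decrease each $g_e$. Thus $\nu$, restricted to the
nonloops of $N/j$, obeys both speed limits in $N/j$. Its expected rank there
is $\E\,r_N(\Pi+j)-1=f_N(\nu(v))-(1-g_j(\nu(v)))$. Apply
Lemma~\ref{lem:compare} again.
\end{proof}

\subsection{Copies and availability}

Let $\theta_e$ be the first $s$ at which
$\kappa\mu_e/g_e(\nu(s))\ge h_e(s,\nu_e(s))$, with $\theta_e=\sigma$ if there
is none. Since $\kappa<1$, we have $\theta_e>0$. Note that $\nu_e\le C_0$.
Define
\begin{gather*}
 d_e=d(\theta_e,\nu_e(\theta_e)),\qquad x_e=x(d_e),\qquad
 m_e=\mu_e/x_e\ge1,\\
 \chi_e(s)=1-\ee^{-\nu_e(s)/m_e},\qquad
 u_e(s)=\frac{g_e(\nu(s))}{1-\chi_e(s)},\qquad
 \omega_e(s)=\min\Bigl\{1,\frac\kappa{u_e(s)}\Bigr\}.
\end{gather*}
Think of $e$ as $m_e$ copies of size $x_e$, each present with probability
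$\chi_e$. The \emph{availability} $u_e$ is the probability that $e$ is
unspanned when one of its copies is left out. It equals $(1-\chi_e)^{m_e-1}$
times a nonincreasing function of the other intensities. In particular, it is
nonincreasing in $s$, with $u_e(0)=1$.

\begin{lemma}[Shape of the sample]\label{lem:shape}
We have $u_e(\theta_e)\ge\kappa$, with equality if $\theta_e<\sigma$. On
$[\theta_e,\sigma]$ the path $\nu_e$ follows $C_{d_e}$. On all of
$[0,\sigma]$,
\[
 \nu_e'=\frac{\mu_e\omega_e}{1-\chi_e},\qquad \chi_e'=x_e\omega_e,\qquad
 g_e(\nu)\,\nu_e'=\mu_e\min\{\kappa,u_e\}.
\]
Moreover, $d_e\le(1-\kappa)\theta_e$ and $1\le x_e\le2$.
\end{lemma}

\begin{proof}
At $\theta_e$, formula~\eqref{eq:h} gives $h_e=\mu_e/(1-\chi_e)$. The first
assertion now follows from the definition of $\theta_e$ and continuity. Thus
$u_e\ge\kappa$ on $[0,\theta_e]$, and there
$\nu_e'=\kappa\mu_e/g_e=\mu_e\omega_e/(1-\chi_e)$.

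Suppose $\theta_e<\sigma$. Keep the other coordinates of the path fixed, and
continue coordinate $e$ along $C_{d_e}$. The availability along this
continuation is nonincreasing, so it stays at most $\kappa$. The second limit
in~\eqref{eq:ode} is then the smaller one, and the continuation solves the
scalar equation for $\nu_e$. By uniqueness it equals $\nu_e$. This proves the
first identity, and the other two follow from it.

Finally, $x_e(\theta_e-d_e)=\chi_e(\theta_e)=x_e\int_0^{\theta_e}\omega_e$,
and $\omega_e\ge\kappa$. Hence $d_e\le(1-\kappa)\theta_e$. Now~\eqref{eq:half}
gives $\varrho d_e\le1/2$, so $x_e\le2$.
\end{proof}

Define a symmetric nonnegative matrix $H(s)$ by
\[
 H_{ij}=\frac{K_{ij}(\nu)}{(1-\chi_i)(1-\chi_j)}\quad(i\ne j),\qquad
 H_{jj}=\Bigl(1-\frac1{m_j}\Bigr)\frac{K_{jj}(\nu)}{(1-\chi_j)^2}.
\]
Differentiating $u_j=g_j(\nu)\,\ee^{\nu_j/m_j}$ and using $K_{jj}=g_j$ gives
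\begin{equation}\label{eq:du}
 -u_j'(s)=\sum_i\mu_iH_{ij}(s)\,\omega_i(s).
\end{equation}
The next proposition combines the two inequalities of Section~\ref{sec:ineq}.

\begin{proposition}[Spanning under the caps]\label{prop:key}
For every $j$ and all $0<v\le s\le\sigma$,
\begin{equation}\label{eq:key}
 u_j(s)\bigl(1-u_j(v)\bigr)\le\kappa v\sum_i\mu_iH_{ij}(s).
\end{equation}
\end{proposition}

\begin{proof}
Leave out one copy of $j$: put $y_j=(1-1/m_j)\nu_j$ and $y_i=\nu_i$ for
$i\ne j$. Passing from $\nu$ to $y$ divides the probability of every event
contained in $\{j\notin\Pi\}$ by $1-\chi_j$. This applies to $g_j$, $g_{ij}$,
and $K_{ij}$. Since $g_{ij}\le\min\{g_i,g_j\}$, Lemma~\ref{lem:span} gives
\begin{equation}\label{eq:key1}
 u_j(s)(1-u_j(v))\le\sum_iH_{ij}(s)\bigl(1-\chi_i(s)\bigr)
 \int_0^v\frac{\min\{g_i(\nu),g_j(\nu)\}\,\nu_i'}{1-\chi_j}\,d\tau .
\end{equation}
Fix $i$. Put $w_e=\nu_e'/\mu_e$ and $k=\min\{1,w_i/w_j\}$. The caps
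$g_iw_i\le\kappa$ and $g_jw_j\le\kappa$ show that
$\min\{g_i,g_j\}\nu_i'\le\kappa\mu_ik$. The derivative $\chi_j'=x_j\omega_j$
is positive and nondecreasing. Moreover, since $x_j\le2$ and $m_i\le\mu_i$,
\[
 \frac12\int_0^v\frac{k\chi_j'}{1-\chi_j}
 =\frac{x_j}2\int_0^vk\,w_j\le\int_0^vw_i
 =\frac{\nu_i(v)}{\mu_i}\le-\log\bigl(1-\chi_i(s)\bigr).
\]
By Lemma~\ref{lem:two}, the integral in~\eqref{eq:key1} is at most
$\kappa\mu_iv/(1-\chi_i(s))$.
\end{proof}

We also record that availability crosses $\kappa$ at a definite speed:
\begin{equation}\label{eq:cross}
 |u_e(s)-\kappa|\ge\tfrac12\kappa(1-\kappa)\,|s-\theta_e| .
\end{equation}
Indeed, \eqref{eq:du}, \eqref{eq:key}, and $\omega_i\ge\kappa$ give
$-u_e'(s)\ge u_e(s)(1-u_e(v))$ for $v\le s$. For $s>\theta_e$ this implies
$u_e(s)\le\kappa\ee^{-(1-\kappa)(s-\theta_e)}$. For $s<\theta_e$, the gap
$D=u_e(s)-\kappa$ satisfies $D\ge\kappa(1-\kappa-D)(\theta_e-s)$. Each bound
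yields~\eqref{eq:cross}.

\section{The cutoffs and their guarantee}\label{sec:policy}

\paragraph{The rule.}
At a state $(N,t,\mu)$, define the cutoff of $e$ by
\begin{equation}\label{eq:cutoff}
 b_e=\int_0^\sigma\alpha_e(s)\,ds,\qquad
 \alpha_e(s)=\begin{cases}
 1,&s\le\theta_e,\\
 \bigl(qu_e(s)+\theta_eu_e'(s)\bigr)^+,&s>\theta_e.
 \end{cases}
\end{equation}
For $s>\theta_e$ we have $\alpha_e(s)\le q\kappa<1$. Hence
$\theta_e\le b_e\le\sigma$. The cutoffs do not depend on the band.

If these cutoffs are used for time $\delta$ and nothing is accepted, the state
becomes $(N,t+\delta,\hat\mu)$, where $1/\hat\mu_e=1/\mu_e-b_e\delta$. Hats
will mark quantities at this later state. For a function $G$ of the state,
write
\[
 \mathcal DG=\liminf_{\delta\downarrow0}
 \frac{G(N,t+\delta,\hat\mu)-G(N,t,\mu)}\delta .
\]

\begin{proposition}[Local potential bound]\label{prop:local}
At every state and for every $0<v\le\sigma$,
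\[
 \mathcal DG_v+\sum_e\mu_e\Bigl[\min\{b_e,v\}
 +b_e\bigl(G_v(N/e,t,\mu)-G_v(N,t,\mu)\bigr)\Bigr]\ge0 .
\]
\end{proposition}

In words, the band count plus the potential has nonnegative drift. For the
proof, fix the state and $v$. Call $e$ \emph{capped} if $\theta_e\ge v$ and
\emph{uncapped} otherwise.

\subsection{The passage of time}

As time passes the cap tightens, and we slow the sample to comply with it. At
the same time $\mu_e$ grows, and we use this growth to enlarge the copies.

\begin{lemma}[Motion of the sample]\label{lem:motion}
We have $\hat\nu_e(v)\ge\nu_e(v)+\delta\xi_e-o(\delta)$, where, with all
functions evaluated at $v$,
\[
 \frac{g_e\xi_e}{\mu_e}=\begin{cases}
 b_e\chi_eu_e-\kappa v/A,&e\text{ capped},\\
 \theta_e\chi_eu_e-\theta_eu_e/A,&e\text{ uncapped}.
 \end{cases}
\]
\end{lemma}

\begin{proof}
We construct a path $y$ on $[0,v]$ that nearly obeys the speed limits of the
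later state. Implied constants may depend on the fixed state and on $v$. Put
$\lambda=\delta/A$ and $s^-=s/(1+\lambda)$. By~\eqref{eq:clock},
$\hat\kappa=\kappa/(1+\lambda)+O(\delta^2)$. We describe one coordinate and
omit its subscript. Write $\pi=\chi/x$, so $\pi'=\omega$.

For a capped element, set $\tilde\pi(s)=\pi(s^-)$ and
$\tilde x=x(1+xb\delta)$. For an uncapped element, set
$\tilde d=d+\lambda\theta$ and
\[
 \tilde\pi(s)=\begin{cases}\pi(s^-),&s^-\le\theta,\\
 s-\tilde d,&s^-\ge\theta,\end{cases}\qquad
 \tilde x=\min\Bigl\{x(1+x\theta\delta),\frac1{1-\hat\varrho\tilde d}\Bigr\}.
\]
The two formulas for $\tilde\pi$ agree when $s^-=\theta$. We claim that
$\tilde x=x(1+x\theta\delta)+O(\delta^2)$. From~\eqref{eq:clock},
$\varrho\ge A$, and $d\le(1-\kappa)\theta$, we get
\[
 \hat\varrho\tilde d-\varrho d
 =\frac\delta A\Bigl(\varrho\theta-\frac{(\varrho-A)d}{1-\kappa}\Bigr)
 +O(\delta^2)\ge\theta\delta-O(\delta^2).
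\]
On the other hand, the reciprocal of $x(1+x\theta\delta)$ is at least
$1/x-\theta\delta\ge1-\varrho d-\theta\delta$. This proves the claim.

In both cases, for small $\delta$,
$x\le\tilde x\le x(1+\mu b\delta)\le x\hat\mu/\mu$. Hence
$\tilde m=\hat\mu/\tilde x\ge m$. Define
\[
 \tilde\chi=\tilde x\tilde\pi,\qquad y=-\tilde m\log(1-\tilde\chi).
\]
Then $\tilde\chi(s)\ge\chi(s^-)$ and $y(s)\ge\nu(s^-)$ in every coordinate. We
check the two limits at a fixed $s\ne\theta$, for all sufficiently small
$\delta$.

\emph{The cap.} The ratio $g_e(y)/(1-\tilde\chi)$ is
$(1-\tilde\chi)^{\tilde m-1}$ times a nonincreasing function of the other
coordinates. It is therefore at most $u(s^-)$, and
\[
 g_e(y(s))\,y'(s)\le\hat\mu\,\tilde\pi'(s)\,u(s^-).
\]
For $s<\theta$ the right side is
$\hat\mu\kappa/(1+\lambda)=\hat\mu\hat\kappa+O(\delta^2)$. For $s>\theta$ it
is below $\hat\mu\hat\kappa$, because $u(s)<\kappa$ by~\eqref{eq:cross}.

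\emph{The tail limit.} For $s<\theta$, the definition of $\theta$ gives
$\nu'(s)<h(s,\nu(s))$. This strict inequality persists for small $\delta$. For
$s>\theta$ the element is uncapped, and
\[
 y(s)=-\frac{\hat\mu}{\tilde x}\log\bigl(1-\tilde x(s-\tilde d)\bigr),
 \qquad \tilde x\le\hat x(\tilde d).
\]
The expression for $y(s)$ is increasing in $\tilde x$. Hence
$y(s)\le\hat C_{\tilde d}(s)$, and the curve through $(s,y(s))$ has parameter
at least $\tilde d$. Its copies have size at least $\tilde x$.
By~\eqref{eq:h},
$\hat h(s,y(s))\ge\hat\mu\exp(\tilde xy(s)/\hat\mu)=y'(s)$.

Thus the violation $(y_e'-\hat\Gamma_e(s,y))^+$ is $O(\delta^2)$ at each fixed
$s\ne\theta_e$. It is $O(\delta)$ uniformly in $s$, since $\omega$ and
$\Gamma$ are Lipschitz. By dominated convergence its integral is $o(\delta)$.
Lemma~\ref{lem:compare} gives $\hat\nu(v)\ge y(v)-o(\delta)$.

Finally, at $v$ we have
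$y\ge-m\log(1-\tilde\chi)\ge\nu+m(\tilde\chi-\chi)/(1-\chi)$. Up to
$O(\delta^2)$, the quantity $m(\tilde\chi-\chi)$ equals
$\delta\mu(b\chi-v\omega/A)$ for a capped element and
$\delta\mu(\theta\chi-\theta/A)$ for an uncapped one. Multiply by
$g/(1-\chi)=u$, and use $\omega u=\kappa$ in the capped case.
\end{proof}

\subsection{Balancing the charges}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Put $Z_e(v)=\int_0^v\min\{\kappa,u_e\}$. By Lemma~\ref{lem:shape},
$f_N(\nu(v))=\sum_e\mu_eZ_e(v)$. Lemmas~\ref{lem:basic} and~\ref{lem:motion}
and $\dot A=-q(1-A)$ bound the expression in the proposition from below by
$\sum_e\mu_eQ_e$, where
\[
 Q_e=\min\{b_e,v\}-Ab_e(1-g_e)-q(1-A)Z_e+A\,g_e\xi_e/\mu_e
\]
and all functions are evaluated at $v$.

For a capped element, $b_e\ge v$, $Z_e=\kappa v$, and
$1-g_e=1-u_e+\chi_eu_e$. The terms $Ab_e\chi_eu_e$ cancel, leaving
\begin{equation}\label{eq:capped}
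 Q_e=A(1-\kappa)v-Ab_e(1-u_e)
 =A\Bigl[v\bigl(u_e(v)-\kappa\bigr)
 -\bigl(1-u_e(v)\bigr)\int_v^\sigma\alpha_e\Bigr].
\end{equation}
For an uncapped element, put $B_e=\int_0^v\alpha_e$. Then
$\theta_e\le B_e\le\min\{b_e,v\}$, and $g_e=(1-\chi_e)u_e$ gives
\[
 Q_e\ge(1-A)\bigl[B_e-qZ_e-\theta_eu_e\bigr]
 +A\bigl[(B_e-\theta_e)g_e-(b_e-B_e)(1-g_e)\bigr].
\]
As a function of $v$, the first bracket vanishes at $\theta_e$. Its derivative
is $\alpha_e-qu_e-\theta_eu_e'\ge0$. Hence
\begin{equation}\label{eq:uncapped}
 Q_e\ge-A\int_v^\sigma\alpha_e .
\end{equation}

For $s>v$, define the \emph{charge} $\gamma_j(s)$ to be
$\alpha_j(s)(1-u_j(v))$ if $j$ is capped and $\alpha_j(s)$ if it is uncapped.
By~\eqref{eq:capped} and~\eqref{eq:uncapped}, it remains to prove
\begin{equation}\label{eq:goal}
 \int_v^\sigma\sum_j\mu_j\gamma_j(s)\,ds
 \le v\sum_{i:\,\theta_i\ge v}\mu_i\bigl(u_i(v)-\kappa\bigr).
\end{equation}
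Fix $s\in(v,\sigma)$ distinct from every $\theta_e$. Let
$E_s=\{e:\theta_e>s\}$, so that $\omega_e(s)=1$ outside $E_s$. With $H$ and
$\omega$ evaluated at $s$, put
\[
 S_j=\sum_i\mu_iH_{ij},\qquad J_j=\sum_{i\in E_s}\mu_iH_{ij}(1-\omega_i).
\]
By~\eqref{eq:du}, $-u_j'(s)=S_j-J_j\ge0$.

If $j\in E_s$, then $j$ is capped, $\alpha_j(s)=1$, and
$\omega_j=\kappa/u_j(s)$. Proposition~\ref{prop:key} gives
$\gamma_j(s)\le v\,\omega_jS_j$.

If $j\notin E_s$, we claim that $\gamma_j(s)\le vJ_j$.
Proposition~\ref{prop:key} with $\theta_j$ in place of $v$ gives
$\theta_jS_j\ge qu_j(s)>0$. Since
$\alpha_j(s)=(qu_j(s)-\theta_j(S_j-J_j))^+$, it follows that
\[
 \alpha_j(s)\le qu_j(s)J_j/S_j\le\theta_jJ_j .
\]
If $j$ is uncapped, then $\theta_j<v$ and the second bound proves the claim.
If $j$ is capped, the first bound and Proposition~\ref{prop:key} give
$\gamma_j(s)\le q\kappa vJ_j\le vJ_j$.

Now sum over $j$ and use the symmetry of $H$. A pair with $i\in E_s$ and
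$j\notin E_s$ receives the coefficient $\omega_i$ from the charge of $i$, and
$1-\omega_i$ from the charge of $j$. These add up to $1=\omega_j$. Therefore
\[
 \sum_j\mu_j\gamma_j(s)
 \le v\sum_{i\in E_s}\sum_j\mu_i\mu_jH_{ij}\,\omega_j
 =-v\sum_{i\in E_s}\mu_iu_i'(s).
\]
The right side integrates to
$v\sum_{\theta_i\ge v}\mu_i(u_i(v)-u_i(\theta_i))$. Since
$u_i(\theta_i)\ge\kappa$, this proves~\eqref{eq:goal}.
\end{proof}

\subsection{The optimal policy}

We compare the potential directly with the optimal online value. This argument
needs no regularity of the cutoffs as functions of the state.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First suppose that the weight at quantile $U$ is a finite sum
$\sum_k\beta_k\one\{U\le v_k\}$, with $\beta_k>0$ and $0<v_k\le\sigma<1$. Put
\[
 W=\sum_k\beta_kG_{v_k},\qquad \Phi(b)=\sum_k\beta_k\min\{b,v_k\}.
\]
Write $V(N)$ for the optimal online value on $N$. At a state $(N,t,\mu)$, let
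$R$ contain each $e$ independently with probability $p_e=(1-t)\mu_e$, and set
$\VV(N,t,\mu)=\E\,V(N|_R)$. This is a multilinear polynomial in $p$.

Let $b$ be the cutoffs~\eqref{eq:cutoff} at this state. One policy on $N|_R$
applies them to the first arrival and then continues optimally. Hence, for
every $R$,
\[
 \sum_{e\in R}\Bigl[\Phi(b_e)+b_eV\bigl((N|_R)/e\bigr)
 +(1-b_e)V(N|_{R-e})-V(N|_R)\Bigr]\le0 .
\]
Given $e\in R$, the means of $V(N|_{R-e})$ and $V(N|_R)$ are
$\VV-p_e\partial_e\VV$ and $\VV+(1-p_e)\partial_e\VV$, where $\partial_e$
differentiates in $p_e$. Take expectations and divide by $1-t$. Along the
motion that defines $\mathcal D$ we have $\dot p_e=-\mu_e(1-b_ep_e)$, so the
result is
\[
 \mathcal D\VV+\sum_e\mu_e\Bigl[\Phi(b_e)
 +b_e\bigl(\VV(N/e,t,\mu)-\VV(N,t,\mu)\bigr)\Bigr]\le0 .
\]
Here $\mathcal D\VV$ is an ordinary derivative. By
Proposition~\ref{prop:local}, $W$ satisfies the reverse inequality. The
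difference $\Delta=W-\VV$ therefore satisfies
\begin{equation}\label{eq:max}
 \mathcal D\Delta\ge
 \sum_e\mu_eb_e\bigl(\Delta(N,t,\mu)-\Delta(N/e,t,\mu)\bigr).
\end{equation}

We show that $\Delta\le0$ by induction on $|E(N)|$. The empty matroid is
trivial. Suppose $\Delta(N,t_0,\mu^0)>0$, and choose $\eta>0$ so small that
$\Delta-\eta(1-t)$ is positive at this state. This function is continuous.
Also $\Delta\le W\le A\,r_N(E(N))\sum_k\beta_k$, which tends to $0$ as
$t\to1$. Hence $\Delta-\eta(1-t)$ attains a positive maximum over the states
on $N$ with $t\ge t_0$. At a maximizer, $\mathcal D\Delta\le-\eta$. But there
$\Delta(N,t,\mu)>0$, while $\Delta(N/e,t,\mu)\le0$ by induction. This
contradicts~\eqref{eq:max}.

Lemma~\ref{lem:basic} and~\eqref{eq:bands} now give
$\VV(M,t,\one)\ge W(M,t,\one)\ge A\kappa\,P_M(F)$. As $t\to0$, the left side
tends to $V_M(F)$ and $A\kappa$ tends to $c$.

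For a general law, the weight is a nonincreasing function of the quantile.
Almost everywhere, it is an increasing limit of step functions of the form
above. A policy for one of these step functions can be run on the quantiles of
the actual weights, and it then earns at least as much. The prophet's values
converge by monotone convergence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prices}]
Esfandiari and Hajiaghayi~\cite[Appendix~B]{EH26} prove that, for every
matroid of positive rank, one table of quantile cutoffs attains the ratio
$\inf_FV_M(F)/P_M(F)$ on all common laws simultaneously. The table is indexed
by the current minor and the arriving label. Theorem~\ref{thm:main} now gives
part~(a).

Part~(b) is the standard passage from stopping rules to
prices~\cite{CHMS10,CFPV19}. By Myerson's theorem~\cite{Mye81}, the optimal
revenue is $P_M(F)$, where $F$ is the law of the positive part of the ironed
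virtual value. An optimal online policy for $F$ can be chosen to reject zero
weights and to use a quantile cutoff $b$ determined by the minor and the
label. Offer the arriving buyer a lottery over prices that sells with
probability $b$ and attains the ironed revenue curve at $b$. Its expected
payment is the expected weight collected by the cutoff, and the sequence of
minors has the same law. The revenue is therefore $V_M(F)$.
\end{proof}

\section{AI Use Statement}
The arguments and text of this paper were produced by an AI model. The proofs
use no computer calculation and have not been formally verified.

\appendix

\section{Implementing the rule}\label{app:poly}

Assume that $M$ is loopless and nonempty and that $\varepsilon<1$. Let $\zeta$
be a sufficiently small constant multiple of $\varepsilon/n$, and set
$\sigma=1-\zeta$. The algorithm is active during $[\zeta,1-\zeta]$. In this
appendix, $L$ denotes a quantity bounded by a fixed polynomial in
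$n/\varepsilon$. Its value may change between occurrences.

Since $c\ee^{-q}\le A\kappa\le3\ee^{-q}$, integration gives
$c\ee^{-q}\le1-t\le3\ee^{-q}$. In particular, $A\kappa\le5(1-t)$. Also
$q\ge t$. During the active interval, each of $A$, $\kappa$, $1-\kappa$, and
$1/\mu_e$ is therefore at least $1/L$. So is each $\theta_e$, because
$u_e(s)\ge1-\sum_i\nu_i(s)\ge1-Ls$.

\begin{lemma}[Stability]\label{lem:stable}
During the active interval, $G_v$ is $Lv$-Lipschitz and each $b_e$ is
$L$-Lipschitz in $(t,\mu)$. For $0<\lambda<1$, all cutoffs at a state can be
estimated within $\lambda$, with failure probability at most $\lambda^2$,
using $\operatorname{poly}(L,1/\lambda)$ operations and independence queries.
\end{lemma}

\begin{proof}
Suppose a Lipschitz path $y$ starting at $0$ satisfies
\[
 \Gamma_e(s,y)/(1+\eta)\le y_e'\le(1+\eta)\Gamma_e(s,y)
 \qquad\text{for all }e,
\]
where $0<\eta\le1$. Since $\Gamma$ is nondecreasing in $s$,
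Lemma~\ref{lem:compare} with no error term gives $y(s/(1+\eta))\le\nu(s)$ and
$\nu(s/(1+\eta))\le y(s)$. Both paths have speed at most $L$, so
\begin{equation}\label{eq:stable}
 \|y(s)-\nu(s)\|_1\le L\eta s .
\end{equation}
The field $\Gamma$ is at least $\kappa$ and is $L$-Lipschitz in $(s,y,t,\mu)$.
Thus~\eqref{eq:stable} applies to the solution at a nearby state, with $\eta$
at most $L$ times the distance between the states. As $f_N$ is $1$-Lipschitz
in $\ell_1$ and $f_N(\nu(v))\le Lv$, this proves the assertion about $G_v$.

Inequality~\eqref{eq:stable} also applies to an Euler polygon
for~\eqref{eq:ode} whose mesh and slope errors are at most $\eta/L$. The
probabilities $g_e$ and $K_{ij}$ can be estimated to inverse-polynomial
accuracy by sampling and Hoeffding's inequality. Each span test uses $O(n)$
queries. The clock and $d(s,y)$ are computed by quadrature and bisection.

By Lemma~\ref{lem:shape}, $d_e=d(\sigma,\nu_e(\sigma))$ and
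$\chi_e\le\sigma$. Hence $x_e,\chi_e,u_e,\omega_e,H$, and $u_e'$ are
$L$-Lipschitz functions of $(\nu(s),\nu(\sigma),t,\mu)$, computable in the
same way. By~\eqref{eq:cross}, a uniform error $\eta$ in $u_e-\kappa$
determines $\theta_e$ within $L\eta$. Substituting in~\eqref{eq:cutoff} proves
both assertions about $b_e$.
\end{proof}

\begin{algorithm}[H]
\caption{The sampled cutoff rule, with accuracy parameter $\lambda$}
\label{alg:main}
\begin{enumerate}[leftmargin=*,itemsep=2pt]
\item Draw $n$ independent uniform times, sort them, and assign them to the
arrivals in order. Reject all arrivals outside $[\zeta,1-\zeta]$. Start with
$N=M$.
\item Maintain cutoffs $\tilde b_e\in[0,1]$ and rates
$\mu_e=1/(1-\int_\zeta^t\tilde b_e)$. At times
$\zeta,\zeta+\lambda,\zeta+2\lambda,\ldots$ and after every acceptance, reset
$\tilde b$ to the estimate from Lemma~\ref{lem:stable} at $(N,t,\mu)$.
\item Accept an arrival $e$ if $e\in E(N)$ and $U_e\le\tilde b_e$. Then
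replace $N$ by $N/e$ and delete its loops. A rejection does not change the
state.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Algorithm~\ref{alg:main} accepts an independent set and makes at most
$n+1+1/\lambda$ estimates. Choose $\lambda$ small enough that their total
failure probability is at most $\zeta$. This bound holds conditionally on all
arrival times and quantiles. For the analysis, replace a failed estimate by
the exact cutoffs. This changes the expected count in band $v$ by at most
$\zeta nv$. We then have $|\tilde b_e-b_e|\le L\lambda$ at all active times.

Condition on the sampling randomness and on the acceptances before time $t$.
The past cutoffs are then fixed. For $e\in E(N)$, the history says exactly
that its pair of arrival time and quantile lies outside the region under its
past cutoffs. These pairs remain independent, and each is uniform on a set of
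area $1/\mu_e$. Thus $e$ is accepted at rate $\mu_e\tilde b_e$, and it is
accepted in band $v$ at rate $\mu_e\min\{\tilde b_e,v\}$.

Fix $v\le\sigma$. Replacing $b$ by $\tilde b$ changes the expression in
Proposition~\ref{prop:local} by at most $L\lambda v$. Indeed, $G_v$ is
$Lv$-Lipschitz and at most $Lv$, and $\min\{b_e,v\}$ changes only if
$v\ge\theta_e-L\lambda\ge1/L$. Between acceptances $G_v$ is Lipschitz in time,
so we may integrate the drift. The expected band count $T(v)$ of the algorithm
satisfies
\[
 T(v)\ge G_v(M,\zeta,\one)-\E\,G_v(N,1-\zeta,\mu)-L\lambda v-\zeta nv .
\]
By Lemma~\ref{lem:basic}, the first term is at least $(c-O(\zeta))R_M(v)$. The
caps give $G_v\le A\kappa v\sum_{e\in E(N)}\mu_e$. Each
$\mu_e\one\{e\in E(N)\}$ is a supermartingale, since it grows at relative rate
$\mu_e\tilde b_e$ and drops to zero at no smaller rate. The second term is
therefore at most $5\zeta nv$.

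Since $R_M(v)\ge v$, an inverse-polynomial choice of $\lambda$ gives
$T(v)\ge(c-\varepsilon/2)R_M(v)$ for all $v\le\sigma$. For $v>\sigma$, use
$T(v)\ge T(\sigma)$ and $R_M(\sigma)\ge\sigma R_M(v)$. Integrating over bands
as in~\eqref{eq:bands} proves the theorem.
\end{proof}

\section{Certifying the bound on copy sizes}\label{app:clock}

Inequality~\eqref{eq:half} states that $\int_0^qA(q')\,dq'\le(1+q)/2$. It
suffices to prove $\int_0^\infty(A-\frac12)^+\,dq\le\frac12$. Since $c<3/4$,
we have $A\le3\psi/(1+3\psi)$. The function $\psi$ is decreasing, with
$\psi(1.5)<0.56$ and $\psi(2.3)<1/3$. Hence $A\le0.75$ on $[0,1.5]$,
$A\le0.63$ on $[1.5,2.3]$, and $A\le1/2$ afterwards. The integral is at most
\[
 1.5\cdot0.25+0.8\cdot0.13=0.479<\tfrac12 .
\]

\end{document}
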